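\documentclass[12pt,a4paper]{article}
\usepackage{a4wide}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\N{\mathbb{N}}
\newcommand\T{\mathbb{T}}
\newcommand\one{\mathbf{1}}
\newcommand\cE{\mathcal{E}}
\newcommand\cD{\mathcal{D}}
\newcommand\cW{\mathcal{W}}
\newcommand\cB{\mathcal{B}}
\newcommand\cF{\mathcal{F}}
\newcommand\cM{\mathcal{M}}
\newcommand\qq{\mathfrak{q}}
\newcommand\ba{\mathbf{a}}
\newcommand\eps{\varepsilon}
\newcommand\les{\lesssim}
\newcommand\ges{\gtrsim}
\newcommand\wto{\rightharpoonup}
\newcommand\wE{\widetilde E_n}
\newcommand\bext{b_{\mathrm{ext}}}
\newcommand\Div{\operatorname{div}}
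\newcommand\Per{\operatorname{Per}}
\newcommand\supp{\operatorname{supp}}
\newcommand\dist{\operatorname{dist}}
\newcommand\loc{\mathrm{loc}}
\newcommand{\step}[1]{\smallskip\noindent{\it Step #1.}}

\begin{document}

\title{The branched transport limit of the Ginzburg-Landau functional for all type-I superconductors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We prove that in weak applied fields the three-dimensional Ginzburg-Landau energy of a plate $\Gamma$-converges to a branched transport functional. This holds for every Ginzburg-Landau parameter $\kappa<1/\sqrt2$, and for uniform branching, non-uniform branching and the crossover between them. Conti, Goldman, Otto and Serfaty had treated uniform branching with $\kappa\to0$. The surface tension in the limit is that of the planar wall, whose optimality we prove by a calibration. We also show that flux quantization is necessary, and we sharpen the scaling law of Conti, Otto and Serfaty to an asymptotic equality.
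\end{abstract}

\section{Introduction}

When a superconducting plate of type I is placed in a weak perpendicular magnetic field, the flux crosses it through thin regions of normal phase. Landau predicted that these regions branch as they approach the faces. In the Ginzburg-Landau theory, a plate of thickness $2T$ with lateral period $L_0$ is described by the energy
\[
E_{\rm GL}(u,A):=\int_{Q_{L_0}\times(-T,T)}|\nabla_Au|^2+\frac{\kappa^2}2(1-|u|^2)^2\,dx+\int_{Q_{L_0}\times\R}|\nabla\times A-\bext e_3|^2\,dx .
\]
Here $Q_L:=(-L/2,L/2)^2$, $u$ is the complex order parameter, $A$ is the vector potential, $\nabla_Au:=\nabla u-iAu$, and $\bext>0$ is the applied field. The material is of type I if $\kappa<1/\sqrt2$. We use the parameters
\[
\alpha:=\frac{\kappa T}{\sqrt2},\qquad \beta:=\frac{\sqrt2\,\bext}{\kappa},\qquad \Lambda:=\frac{\kappa L_0}{\sqrt2},\qquad q:=\frac{\sqrt2}{\kappa}>2 .
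\]

The scaling of the minimal energy was found in \cite{CKO,CCKO} for a sharp-interface model and in \cite{COS} for $E_{\rm GL}$. If $\alpha\beta^{7/2}\gg1$, the optimal constructions spread the flux uniformly over the faces. If $\alpha\beta^{7/2}\ll1$, they consist of isolated trees. Conti, Goldman, Otto and Serfaty \cite{CGOS} proved $\Gamma$-convergence to a branched transport functional under the two hypotheses $\kappa\to0$ and $\alpha\beta^{7/2}\to\infty$. They also conjectured that the flux quantization used in their construction is necessary.

Both hypotheses have been discussed since. Cosenza, Goldman and Zilio \cite{CGZ} proved, as a first step towards fixed $\kappa$, that the two-dimensional energy $\Gamma$-converges to a multiple of the perimeter. Their constant is given by a cell problem, and they conjectured that the optimal profile is one-dimensional. For the crossover $\alpha\beta^{7/2}\sim1$, De Philippis, Goldman and Ruffini \cite{DGR} proposed a functional with an $H^{-1/2}$ boundary term and left its derivation open. That functional and its half-space version are studied in \cite{DGR,CGK,CGO,LY}. In particular, Lei and Yang \cite{LY} proved that in the half-space the surface flux has dimension $8/5$. For the derivation of reduced models they also point to a work of Cosenza, which we have not been able to consult and which may overlap with the crossover case below.

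In this paper we remove both hypotheses, and we then remove the restriction to a bounded number of trees per period. We use the variable $y=\kappa x/\sqrt2$ and measure the field $B=\nabla\times A$ in units of $\kappa/\sqrt2$. The excess energy $\frac\kappa{\sqrt2}\big(E_{\rm GL}-2TL_0^2(\sqrt2\kappa\bext-\bext^2)\big)$ then becomes
\begin{equation}\label{E}
\begin{gathered}
E(u,A):=\int_{Q_\Lambda\times(-\alpha,\alpha)}\cE\,dy+\int_{Q_\Lambda\times\{|y_3|>\alpha\}}|B-\beta e_3|^2\,dy,\\
\cE:=|\nabla_{qA}u|^2+(1-|u|^2)^2+|B|^2-2B_3 .
\end{gathered}
\end{equation}
No term has been dropped. The flux quantization condition $\bext L_0^2\in2\pi\Z$ reads
\begin{equation}\label{quant}
q\beta\Lambda^2\in2\pi\Z .
\end{equation}

We consider arbitrary sequences of parameters with
\begin{equation}\label{regime}
\kappa_n\to\kappa\in[0,1/\sqrt2),\qquad\alpha_n\to\infty,\qquad\beta_n\to0 .
\end{equation}
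After passing to a subsequence, one of the following holds, and we define the radius $r_n$ of a typical tube accordingly.
\begin{itemize}
\item[(a)] \emph{Uniform branching and crossover:} $\alpha_n\beta_n^{7/2}\to\lambda^3\in(0,\infty]$. We set $r_n:=\alpha_n^{2/3}\beta_n^{1/3}$.
\item[(b)] \emph{Non-uniform branching:} $\alpha_n\beta_n^{7/2}\to0$. We set $r_n:=\alpha_n^{4/7}$ and $\lambda:=1$.
\end{itemize}
The width of a tree is $\ell_n:=\alpha_nr_n^{-1/2}$. We let $\theta_n:=r_n/\ell_n$ and introduce the rescaled flux, period, energy and normal density
\[
\Phi_n:=\frac{\beta_n\Lambda_n^2}{r_n^2},\qquad L_n:=\frac{\Lambda_n}{\ell_n},\qquad\wE:=\frac{E}{r_n\alpha_n},\qquad\chi_n(x):=\frac{1-|u_n|^2(\ell_nx',\alpha_nx_3)}{\theta_n^2}.
\]
If $\Phi_n\to\Phi\in(0,\infty)$, then $L_n\to L:=\Phi^{1/2}$ in case (a) and $L_n\to\infty$ in case (b).

To define the surface tension, call $(F,a)$ a \emph{profile} if $F:\R\to[0,1]$ and $a:\R\to\R$ are Lipschitz and, for some $R$, $(F,a)=(0,s)$ for $s\le-R$ and $(F,a)=(1,0)$ for $s\ge R$. Then
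\begin{equation}\label{sigma}
\sigma(\kappa):=\inf G(F,a),\qquad G(F,a):=\int_\R\dot F^2+q^2a^2F^2+(1-F^2)^2+\dot a^2-2\dot a\,ds .
\end{equation}
For $\kappa=0$ we require $a=\min(s,0)$ and $F=0$ on $s\le0$, and omit the term with $q$. This gives $\sigma(0)=4/3$.

The limit objects are measures $\mu=\mu_z\otimes dz$ on $X\times[-1,1]$, where $X$ is the torus $\T_L$ in case (a) and $\R^2$ in case (b). Their \emph{flux} $\mu_z(X)$ does not depend on $z$. If $\mu_z=\sum_i\phi_i\delta_{X_i(z)}$, then (see Section \ref{sec:limit} for the precise definition)
\[
I(\mu)=\int_{-1}^1\sum_i\big(K\sqrt{\phi_i}+\phi_i|\dot X_i|^2\big)\,dz,\qquad K:=2\sqrt\pi\,\sigma(\kappa).
\]
We set
\[
J(\mu):=\begin{cases}I(\mu)+\lambda\sum_\pm\|\mu_{\pm1}-1\|^2_{H^{-1/2}(\T_L)}&\text{in case (a)},\\[3pt] I(\mu)+\sum_\pm\|\mu_{\pm1}\|^2_{H^{-1/2}(\R^2)}&\text{in case (b)}.\end{cases}
\]
For $\lambda=\infty$ the boundary term stands for the constraint $\mu_{\pm1}=1$.

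In case (a) we say that $(u_n,A_n)$ converges to $\mu$ if $\chi_n\wto\mu$. In case (b) trees can drift apart, so the limit is a finite or countable family $\mu=(\mu^j)$. Convergence then means that $\chi_n(\cdot+x_n^j)\wto\mu^j$ for some points $x_n^j\in\T_{L_n}$ whose mutual distances diverge. The flux and the energy $J$ of a family are the sums of those of its members.

\begin{theorem}\label{main}
Assume \eqref{regime}, let (a) or (b) hold, and let $\Phi_n\to\Phi\in(0,\infty)$.
\begin{enumerate}
\item[(i)] If $\sup_n\wE(u_n,A_n)<\infty$, then \eqref{quant} holds for all large $n$. A subsequence of $(u_n,A_n)$ converges to some $\mu$ of flux $\Phi$, and along it
\[\liminf_{n\to\infty}\wE(u_n,A_n)\ge J(\mu).\]
\item[(ii)] If \eqref{quant} holds for all $n$, then for every $\mu$ of flux $\Phi$ with $J(\mu)<\infty$ there are $(u_n,A_n)$ converging to $\mu$ with
\[\limsup_{n\to\infty}\wE(u_n,A_n)\le J(\mu).\]
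\end{enumerate}
\end{theorem}
\begin{proof}
Part (i) is proved in Section \ref{sec:prooflower} and part (ii) in Section \ref{sec:proofupper}.
\end{proof}

The main theorem of \cite{CGOS} is the case $\kappa=0$, $\lambda=\infty$. The scaling law of \cite{COS} holds for arbitrarily large periods, which a $\Gamma$-limit at fixed $\Phi$ does not reach. Our second result covers these periods. Let $\Theta$ be the infimum of $J(\mu)$ divided by the flux of $\mu$, taken over all nonzero measures $\mu$ and, in case (a), over all $L>0$.

\begin{theorem}\label{thermo}
Assume \eqref{regime} and \eqref{quant}, let (a) or (b) hold, and let $\Phi_n\to\infty$. Then $\Phi_n^{-1}\inf\wE\to\Theta$. In the original variables,
\[
\frac{\inf E_{\rm GL}}{L_0^2}=2T(\sqrt2\kappa_n\bext-\bext^2)+(\Theta+o(1))\,\frac{\kappa_n}{\sqrt2}\begin{cases}\alpha_n^{1/3}\beta_n^{2/3}&\text{in case (a)},\\ \alpha_n^{3/7}\beta_n&\text{in case (b)}.\end{cases}
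\]
\end{theorem}
\begin{proof}
This follows from Propositions \ref{thermolower} and \ref{thermoupper}.
\end{proof}

Multiplying horizontal lengths by $t$ and fluxes by $t^2$ shows that $\Theta=c_1\sigma(\kappa)^{2/3}$ for $\lambda=\infty$. Multiplying the fluxes by $t^3$ instead shows that $\Theta=c_2\sigma(\kappa)^{4/7}$ in case (b). The constants $c_1,c_2$ are universal, and positive by \cite{COS}; we do not compute them. We do not treat $\kappa_n\to1/\sqrt2$ or fields $\beta$ of order one.

Let us describe the proofs. For fixed $\kappa$ the field penetrates the whole wall, so the reduction to a scalar Modica-Mortola energy made in \cite{CGOS} loses a constant. We use instead a family of Bogomol'nyi-type identities indexed by a function $b$ of $|u|$. The identity used in \cite{COS} corresponds to $b=1-|u|^2$, and functions of $|u|$ appear as test functions in \cite[Lemma 6.5]{CGOS}. The new point is that the right $b$ is the field of the planar wall of Chapman, Howison, McLeod and Ockendon \cite{CHMO}, expressed as a function of its order parameter. This choice is admissible for every $\kappa<1/\sqrt2$, and it gives the sharp constant. It also identifies the constant of \cite{CGZ} (Remark \ref{rem:CGZ}).

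For compactness we replace $B$ by a gauge-invariant vorticity, a tool familiar from type-II superconductors \cite{SS}. It is divergence free and vanishes in the superconducting phase, which makes all estimates local. For the upper bound we follow the plan of \cite{CGOS}: approximation by graphs, quantization, tubes, and reconstruction of the phase. We obtain the graphs by choosing paths at random, and we refine them near the faces until the exterior energy converges. For Theorem \ref{thermo} we select a cell by averaging, in the spirit of \cite{ACO}. We then keep only one half of the plate and reflect it, so that a single trace has to be made periodic.

Section \ref{sec:not} fixes notation. Section \ref{sec:GL} contains the calibration, and Section \ref{sec:limit} the density result for the limiting energy. The two halves of Theorem \ref{main} are proved in Sections \ref{sec:lower} and \ref{sec:upper}, and Theorem \ref{thermo} in Section \ref{sec:large}.

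\section{Notation and preliminary results}\label{sec:not}

A prime denotes the two horizontal components, and $\T_L:=\R^2/L\Z^2$. Functions on $\T_L$ are identified with periodic functions, and $|x|$ then denotes the distance to $L\Z^2$. Weak convergence of measures is tested against continuous functions with compact support. When we restrict a function to a horizontal plane, we always avoid a null set of heights. We write $\les$ and $\sim$ for estimates up to constants independent of $n$, and we often drop the index $n$.

Set $\lambda_n:=\theta_n^2r_n^{1/2}=r_n^{7/2}\alpha_n^{-2}$ and $\bar\mu_n:=\beta_n\theta_n^{-2}=\Phi_n/L_n^2$. In both regimes
\begin{equation}\label{params}
\theta_n\to0,\qquad r_n\to\infty,\qquad\lambda_n\to\lambda>0,\qquad\alpha_n=r_n^{3/2}/\theta_n,\qquad\bar\mu_n\to\bar\mu,
\end{equation}
where $\bar\mu=\bar\mu_n=1$ in case (a) and $\bar\mu=0$ in case (b).

For a signed measure $g$ on $X=\T_L$ or $X=\R^2$ we let
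\[
\|g\|^2_{H^{-1/2}(X)}:=\sup\Big\{2\int_X\Psi(\cdot,0)\,dg-\int_{X\times(0,\infty)}|\nabla\Psi|^2\ :\ \Psi\in C_c^\infty(X\times[0,\infty))\Big\}.
\]
This is the minimum of $\int|H|^2$ among divergence-free fields on $X\times(0,\infty)$ with $H_3(\cdot,0)=g$. For a positive measure $\nu$, with mean density $\bar\nu$ on the torus, it is classical that
\begin{equation}\label{kernel}
\|\nu\|^2_{H^{-1/2}(\R^2)}=\iint\frac{d\nu(x)\,d\nu(y)}{2\pi|x-y|},\qquad\|\nu-\bar\nu\|^2_{H^{-1/2}(\T_L)}=\iint G_L(x-y)\,d\nu(x)\,d\nu(y),
\end{equation}
where $G_L$ is continuous away from $0$ and $|G_L(x)-(2\pi|x|)^{-1}|\le C/L$.

If $Q$ is a square of side $S$ and $\bar\Psi$ is the mean of $\Psi(\cdot,0)$ over $Q$, the Sobolev inequalities give, with $C$ independent of $S$,
\begin{equation}\label{sobolev}
\|\Psi(\cdot,0)-\bar\Psi\|_{L^4(Q)}+\|\Psi-\bar\Psi\|_{L^6(Q\times(0,S))}\le C\|\nabla\Psi\|_{L^2(Q\times(0,S))}.
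\end{equation}
By duality and the Cauchy-Schwarz inequality we obtain the following.

\begin{lemma}\label{neutral}
Let $g_k$ have mean zero and be supported in a square $Q^k\subset\T_L$. If every point belongs to at most $N$ of these squares, then $\|\sum_kg_k\|^2_{H^{-1/2}(\T_L)}\le CN\sum_k\|g_k\|^2_{L^{4/3}}$, with $C$ universal.
\end{lemma}

For a positive measure $\nu$ on an open set $O$, we let $P(\nu;O):=\sum_{x\in O}\nu(\{x\})^{1/2}$ if $\nu$ is purely atomic in $O$, and $P(\nu;O):=\infty$ otherwise. The next lemma is a local form of \cite[Lemma 6.6]{CGOS}; the proof is the concentration argument of Lions \cite{Lions}.

\begin{lemma}\label{iso}
Let $O\subset\R^2$ be open, $S_n\subset O$, $\theta_n\to0$ and $\theta_n^{-2}\one_{S_n}\wto\nu$ in $O$. Then $\liminf_n\theta_n^{-1}\Per(S_n;O)\ge2\sqrt\pi\,P(\nu;O)$.
\end{lemma}
\begin{proof}
We may assume that $\theta_n^{-1}|D\one_{S_n}|\wto\varpi$, a finite measure. For $0\le\psi\in C_c^1(O)$, apply the sharp inequality $2\sqrt\pi\|v\|_{L^2}\le\int|Dv|$ to $v=\theta_n^{-1}\psi\one_{S_n}$. The term containing $\nabla\psi$ is $O(\theta_n)$, so $2\sqrt\pi(\int\psi^2d\nu)^{1/2}\le\int\psi\,d\varpi$. Hence $4\pi\nu(Y)\le\varpi(Y)^2$ for every Borel set $Y$. The complement of the atoms of $\varpi$ can be cut into pieces of arbitrarily small $\varpi$-measure, so it is $\nu$-negligible. Summing over the atoms concludes the proof.
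\end{proof}

\section{The Ginzburg-Landau functional}\label{sec:GL}

We write $f:=|u|$, $j:=\operatorname{Im}(\bar u\,\nabla_{qA}u)$ and $p:=j/f$, with $p:=0$ on $\{f=0\}$. Then $|\nabla_{qA}u|^2=|\nabla f|^2+|p|^2$ almost everywhere. As in \cite{CGOS}, we impose periodicity only on observable quantities. A pair $(u,A)$ is \emph{admissible} if $u\in H^1_\loc(\R^2\times[-\alpha,\alpha];\mathbb C)$, $A\in H^1_\loc(\R^3;\R^3)$, the fields $f$, $j$, $B$ are $Q_\Lambda$-periodic, and $B-\beta e_3\in L^2(Q_\Lambda\times\R)$. Since $\Div B=0$, the flux of $B$ through every horizontal section $Q_\Lambda\times\{y_3\}$ is $\beta\Lambda^2$. This is the only fact used in passing from $E_{\rm GL}$ to \eqref{E}.

\subsection{A family of lower bounds}

\begin{lemma}\label{curl}
Let $h:[0,\infty)\to\R$ be Lipschitz and constant on $[1,\infty)$, with $h(0)=0$ and $|\dot h(t)|\le Ct$. Then, in the sense of distributions in the plate,
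\[
\nabla\times\Big(\frac{h(f)}f\,p\Big)=\frac{\dot h(f)}f\,\nabla f\times p-q\,h(f)B .
\]
\end{lemma}
\begin{proof}
Suppose first that $h$ is smooth and vanishes near $0$. For smooth $(u,A)$, write locally $u=fe^{i\vartheta}$ on $\{f>0\}$. Then $p/f=\nabla\vartheta-qA$ and the identity is the product rule. Both sides are continuous under $H^1_\loc$ convergence of $(u,A)$, so it holds for all admissible pairs. For general $h$, choose $\dot h_k\in C_c^\infty(0,1)$ with $|\dot h_k(t)|\le 2Ct$ and $\dot h_k\to\dot h$ a.e. Since $\nabla f=0$ a.e.\ on the preimage under $f$ of a null set, dominated convergence applies.
\end{proof}

Let $\cB_q$ be the set of Lipschitz functions $b$ on $[0,1]$ with
\[
b(0)=1,\qquad|\dot b(t)|\le qt,\qquad0\le b(t)\le1-t^2 .
\]
For $b\in\cB_q$ we define the weight
\[
\omega_{b,q}(t):=2\Big(1-\frac{\dot b(t)^2}{q^2t^2}\Big)^{1/2}\big((1-t^2)^2-b(t)^2\big)^{1/2}.
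\]
We extend $b$ and $\omega_{b,q}$ by zero for $t>1$. Finally, we introduce the nonnegative density
\[
\cD:=|\nabla_{qA}u|^2+|B'|^2+(B_3-1+f^2)^2+\min(f^2,1)(1-f^2)^2 .
\]

\begin{proposition}\label{calib}
Let $q\ge q_1>2$ and $b\in\cB_q$. For every admissible pair and almost every height in $(-\alpha,\alpha)$,
\begin{equation}\label{slice}
\int_{Q_\Lambda}\cE\,dy'\ge\int_{Q_\Lambda}\omega_{b,q}(f)|\nabla'f|+|B'|^2\,dy'\qquad\text{and}\qquad\int_{Q_\Lambda}\cD\,dy'\le C(q_1)\int_{Q_\Lambda}\cE\,dy' .
\end{equation}
\end{proposition}
\begin{proof}
Lemma \ref{curl} with $h=1-b$ gives
\begin{multline}\label{identity}
\cE-\frac2q\,\nabla'\times\Big(\frac{1-b(f)}f\,p'\Big)=|\nabla'f|^2+|p'|^2+\frac{2\dot b(f)}{qf}\,\nabla'f\times p'\\
+(1-f^2)^2-b(f)^2+(B_3-b(f))^2+|(\nabla_{qA}u)_3|^2+|B'|^2 .
\end{multline}
By periodicity the curl integrates to zero on almost every section. Minimizing in $p'$ bounds the first three terms on the right from below by $(1-\dot b(f)^2/(qf)^2)|\nabla'f|^2$. The first inequality now follows from $x^2+y^2\ge2xy$.

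For the second, take $b=(1-q_0t^2/2)_+$ with $q_0:=1+q_1/2\in(2,q_1)$. The first three terms are then at least $(1-q_0/q_1)(|\nabla'f|^2+|p'|^2)$. Moreover, $(1-t^2)^2-b^2$ is bounded from below both by $c(q_1)\min(t^2,1)(1-t^2)^2$ and by $(1-t^2-b)^2$. So the right-hand side of \eqref{identity} controls $\cD$.
\end{proof}

\subsection{The surface tension}

We use the following result of \cite{CHMO}, written in our units. For $2<q<\infty$ the system
\begin{equation}\label{ode}
\ddot F=q^2a^2F-2F(1-F^2),\qquad\ddot a=q^2F^2a
\end{equation}
has a solution on $\R$ with $0<F<1$ increasing, $(F,a-s)\to(0,0)$ as $s\to-\infty$, and $(F,a)\to(1,0)$ as $s\to+\infty$. By comparison with linear equations, these limits and those of the derivatives are approached exponentially fast. See \cite{AS} for the precise tails.

\begin{proposition}\label{tension}
For $0<\kappa<1/\sqrt2$ and $q=\sqrt2/\kappa$ one has $\sigma(\kappa)=\max_{b\in\cB_q}\int_0^1\omega_{b,q}>0$. Moreover, for every $\kappa\in[0,1/\sqrt2)$ and $\delta>0$ there are $q'\in(2,q)$ and $b\in\cB_{q'}$ with $\int_0^1\omega_{b,q'}\ge(1-\delta)\sigma(\kappa)$. Here $q=\infty$ if $\kappa=0$.
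\end{proposition}
\begin{proof}
\step{1 (Lower bound)} Given a profile, apply \eqref{identity} to $u=F(y_1)$ and $A=a(y_1)e_2$. The curl is a multiple of the derivative of $(1-b(F))a$, which has compact support. Hence $G(F,a)\ge\int\omega_{b,q}(F)|\dot F|\ge\int_0^1\omega_{b,q}$. The function $b$ used at the end of the previous proof shows that $\sigma>0$.

\step{2 (The planar wall defines an element of $\cB_q$)} Let $(F,a)$ be the solution of \eqref{ode}. The function $a^2$ is convex and tends to $0$ at $+\infty$, so $a$ has no zero. Thus $a<0$, and $\dot a$ decreases from $1$ to $0$. The system has the first integral
\begin{equation}\label{first}
\dot F^2-q^2a^2F^2=(1-F^2)^2-\dot a^2 .
\end{equation}
We claim that $S:=1-F^2-\dot a$ is positive; compare the pointwise bounds for vortices in \cite{JT}. At a point where $S\le0$, \eqref{first} gives $|\dot F|\le q|a|F$, and therefore
\[
\dot S=-2F\dot F+q^2F^2|a|\ge q(q-2)F^2|a|>0 .
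\]
So if $S(s_0)\le0$, then $S$ is negative and increasing on $(-\infty,s_0)$. This contradicts $S(-\infty)=0$.

We conclude that $0<\dot a<1-F^2$ and, by \eqref{first}, that $\dot F>q|a|F$. Define $b$ by $b(F(s))=\dot a(s)$. Then $\dot b(F)=q^2F^2a/\dot F$, so $|\dot b(t)|<qt$ and $b\in\cB_q$.

\step{3 (Equality)} By \eqref{first}, $\omega_{b,q}(F)\dot F=2((1-F^2)^2-\dot a^2)$. Integrating by parts, $\int q^2a^2F^2=\int a\ddot a=\int\dot a(1-\dot a)$. Using \eqref{first} once more,
\[
G(F,a)=2\int_\R(1-F^2)^2-\dot a^2\,ds=\int_0^1\omega_{b,q}.
\]
Cutting off the exponential tails gives profiles whose energies tend to this value. This proves the first claim.

\step{4 (Approximation)} If $q<\infty$, then $(1-\eps)b+\eps(1-t^2)$ belongs to $\cB_{q'}$ with $q'=(1-\eps)q+2\eps<q$. Its weight converges boundedly and pointwise to $\omega_{b,q}$ as $\eps\to0$. If $q=\infty$, take $b=(1-Mt^2)_+$ and $q'=M^2$. As $M\to\infty$ the weight tends to $2(1-t^2)$, whose integral is $4/3$.
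\end{proof}

\begin{remark}\label{rem:CGZ}
The constant $\sigma_\kappa$ of \cite{CGZ} equals $\sigma(\kappa)/\sqrt2$, so the one-dimensional profile is optimal in their cell problem. Indeed, in the variable $y=x/(\sqrt2\eps)$ their functional is $\eps\int(\cE-\frac2q\nabla'\times j')\,dy'$. Profiles are competitors in the definition of $\sigma_\kappa$, which gives one inequality. For the other, apply \eqref{slice} to their recovery sequence for a strip, and use the lower semicontinuity of the total variation.
\end{remark}

\section{The limiting energy}\label{sec:limit}

Let $X=\T_L$ or $X=\R^2$. We consider weakly continuous families $(\mu_z)_{z\in[-1,1]}$ of finite positive measures on $X$, and write $\mu=\mu_z\otimes dz$. For a measure $m=v\mu$ with $\partial_z\mu+\Div'm=0$ and an open set $O\subset X$, let
\[
I(\mu,m;O):=\int_{-1}^1K\,P(\mu_z;O)\,dz+\int_{O\times(-1,1)}|v|^2\,d\mu,\qquad I(\mu):=\inf_mI(\mu,m;X).
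\]
Up to the value of $K$ and the normalization by $L^2$, this is the functional of \cite{CGOS}.

For a finite measure $\Pi$ on paths $\gamma:[-1,1]\to X$, let $\mu_z$ be the image of $\Pi$ under $\gamma\mapsto\gamma(z)$, and set
\[
I(\Pi):=\int KP(\mu_z;X)\,dz+\iint|\dot\gamma|^2\,dz\,d\Pi .
\]
Then $I(\mu)\le I(\Pi)$. By the superposition principle \cite[Theorem 8.2.1]{AGS}, every $\mu$ with $I(\mu)<\infty$ is obtained from some $\Pi$ with $I(\Pi)=I(\mu)$. The map $\Pi\mapsto I(\Pi)$ is monotone and subadditive. We use the same notation on other intervals of heights.

The following is the dyadic construction of \cite[Proposition 5.2]{CGOS}.

\begin{lemma}\label{tree}
Let $Q$ be a square of side $\eta$ and let $\tau>0$. For $x\in Q$, let $\gamma_x(\tau3^{-k})$ be the center of the dyadic subsquare of side $\eta2^{-k}$ containing $x$. Interpolate linearly and set $\gamma_x(0)=x$. For every positive measure $\nu$ on $Q$, the image $\Pi$ of $\nu$ under $x\mapsto\gamma_x$ satisfies
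\[I(\Pi)\les\tau\,\nu(Q)^{1/2}+\eta^2\nu(Q)/\tau .\]
\end{lemma}
\begin{proof}
Between the heights $\tau3^{-k-1}$ and $\tau3^{-k}$ there are at most $4^{k+1}$ atoms, and their speed is at most $C\eta(3/2)^k/\tau$. Hence this interval costs at most $C(2/3)^k\tau\nu(Q)^{1/2}+C(3/4)^k\eta^2\nu(Q)/\tau$.
\end{proof}

\begin{definition}
A measure $\mu$ is \emph{regular} if there are $\tau\in(0,1)$ and a grid of squares of side $\eta$ with the following properties.
\begin{enumerate}
\item[(i)] For $|z|\le1-\tau$ one has $\mu_z=\sum_i\pi_i\delta_{\gamma_i(z)}$, with finitely many piecewise affine paths $\gamma_i$ that begin and end at centers of grid squares.
\item[(ii)] For $1-\tau3^{-k}\le|z|\le1-\tau3^{-k-1}$ and $k\ge0$, each atom, located at the center of a square of side $\eta2^{-k}$, splits into four equal parts. These move at constant speed to the centers of the four subsquares.
\end{enumerate}
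\end{definition}

The traces $\mu_{\pm1}$ of a regular measure are constant on each grid square. We subdivide the paths at corners and meeting points, and merge segments that coincide. This produces a graph whose edges $e$ meet only at their endpoints. Each edge is an affine path $X_e$ on an interval $[z_e^-,z_e^+]$ of length $t_e$, and carries a flux $\phi_e$. Flux is conserved at interior vertices and, by \cite[Lemma 5.9]{CGOS},
\begin{equation}\label{Igraph}
I(\mu)=\sum_et_e\big(K\sqrt{\phi_e}+\phi_e|\dot X_e|^2\big).
\end{equation}

\begin{proposition}\label{density}
If $J(\mu)<\infty$, then there are regular measures $\mu^k\wto\mu$ with the same flux as $\mu$ and $\limsup_kJ(\mu^k)\le J(\mu)$.
\end{proposition}
\begin{proof}
Choose $\Pi$ with $I(\Pi)=I(\mu)$. If $X=\R^2$, restrict $\Pi$ to the paths that stay in a large ball. This lowers $I$ and, by \eqref{kernel}, the boundary term. Multiplying by a factor close to $1$ restores the flux. So we may assume that $\mu$ has compact support.

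\step{1 (Endpoints on a grid)} Fix a grid of small side $\eta$ and let $\tau:=\eta^{3/2}$. Extend each path to $[-1-\tau,1+\tau]$ by Lemma \ref{tree}, so that it begins and ends at centers of grid squares. At most $C\eta^{-2}$ squares are involved. By the Cauchy-Schwarz inequality the cost is at most $C(\tau/\eta+\eta^2/\tau)\les\eta^{1/2}$. We still call the result $\Pi$.

\step{2 (Finitely many paths)} Fix $\eps>0$. Up to a null set, partition the space of paths into finitely many Borel sets $S_i$ of measures $\pi_i>0$, with two properties. The two endpoints are constant on each $S_i$. Apart from some sets of total measure at most $\eps$, every $S_i$ has diameter at most $\eps$ in the uniform metric.

Draw $\gamma_i\in S_i$ at random with law $\pi_i^{-1}\Pi|_{S_i}$, and let $\hat\Pi:=\sum_i\pi_i\delta_{\gamma_i}$. The expected kinetic energy of $\hat\Pi$ is that of $\Pi$, and $\mathbb E\hat\mu_z=\mu_z$. For a.e.\ $z$ the measure $\mu_z$ is purely atomic, so $\hat\mu_z$ is almost surely carried by its atoms. Jensen's inequality at each atom gives $\mathbb E\,P(\hat\mu_z;X)\le P(\mu_z;X)$. Hence some realization satisfies $I(\hat\Pi)\le I(\Pi)$. It has the same traces as $\Pi$, and it is weakly close to $\Pi$ for small $\eps$.

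\step{3 (Piecewise affine paths)} Replace every $\gamma_i$ by its linear interpolation, with nodes at the two ends and at the points of $z_0+\eps'\Z$. This does not increase the kinetic energy. Let $C_{ik}:=\{z:\gamma_i(z)=\gamma_k(z)\}$. For small $\eps'$, the interpolants of $\gamma_i$ and $\gamma_k$ agree at $z\in C_{ik}$ whenever both adjacent nodes lie in $C_{ik}$. On average over $z_0\in(0,\eps')$, the remaining $z\in C_{ik}$ form a set of measure at most
\[2\eps'+2\sup_{|t|\le\eps'}|C_{ik}\setminus(C_{ik}+t)|,\]
which tends to $0$ with $\eps'$. Outside these exceptional sets no coincidence is lost, so $P$ does not increase. On them $P\le\sum_i\sqrt{\pi_i}$. Thus the energy increases by an arbitrarily small amount.

\step{4 (Boundary layer)} Attach the splitting trees of (ii) at both ends, with height $\tau$. By Lemma \ref{tree} this costs at most $C\eta^{1/2}$. Rescaling $[-1-2\tau,1+2\tau]$ to $[-1,1]$ multiplies $I$ by at most $1+2\tau$ and yields a regular measure.

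Its traces are the averages of $\mu_{\pm1}$ over the grid squares. If $\lambda=\infty$ they equal $1$. Otherwise their energy is given by \eqref{kernel} for $\mu_{\pm1}$, with the kernel replaced by its average over the squares containing $x$ and $y$. The averaged kernel is bounded by $C(1+|x-y|^{-1})$ and converges pointwise off the diagonal. By dominated convergence the boundary terms converge as $\eta\to0$.
\end{proof}

\section{Lower bound}\label{sec:lower}

In this section $(u_n,A_n)$ are admissible pairs and \eqref{params} holds. Fix $\delta>0$, and let $\omega:=\omega_{b,q'}$ be the weight given by Proposition \ref{tension}. For large $n$ we have $q_n\ge q'$, so $b\in\cB_{q_n}$ and $\omega\le\omega_{b,q_n}$.

Fix a smooth $h:[0,\infty)\to[0,1]$ with $h=0$ on $[0,\frac14]$ and $h=1$ on $[\frac12,\infty)$. By Lemma \ref{curl}, the vorticity
\[
\widetilde B:=B+\frac1q\nabla\times\Big(\frac{h(f)}f\,p\Big)=(1-h(f))B+\frac{\dot h(f)}{qf}\nabla f\times p
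\]
is divergence free and has the same flux as $B$ through almost every section. We define functions of $x\in\R^2\times(-1,1)$, with the right-hand sides evaluated at $y=(\ell x',\alpha x_3)$, by
\begin{align*}
(m_n,\mu_n)&:=\theta^{-2}\one_{\{f<1/2\}}(r^{1/2}B',1),&\cD_n&:=r\theta^{-2}\cD,\\
(\tilde m_n,\tilde\mu_n)&:=\theta^{-2}(r^{1/2}\widetilde B',\widetilde B_3),&\cW_n&:=r\theta^{-2}\big(\omega(f)|\nabla'_yf|+|B'|^2\big).
\end{align*}
Then $\partial_3\tilde\mu_n+\Div'\tilde m_n=0$ and $\int_{Q_{L_n}}\tilde\mu_n\,dx'=\Phi_n$.

For $x_3>0$ we set $H_n^\pm(x):=\theta^{-2}(\pm B',B_3-\beta)(\ell x',\pm\alpha\pm\ell x_3)$ and $|H_n|^2:=|H_n^+|^2+|H_n^-|^2$. These fields are divergence free. By \eqref{slice} and a change of variables,
\begin{equation}\label{total}
\int_{Q_{L_n}\times(-1,1)}\cW_n+\lambda_n\int_{Q_{L_n}\times(0,\infty)}|H_n|^2\le\wE,\qquad\int_{Q_{L_n}\times(-1,1)}\cD_n\les\wE .
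\end{equation}

\subsection{Local estimates}

\begin{lemma}\label{pointwise}
Almost everywhere, and for every $t\in(0,1)$,
\begin{gather}
|\tilde\mu_n-\mu_n|\les r^{-1/2}(\cD_n+\mu_n),\qquad|\tilde m_n-m_n|\les r^{-1/2}\cD_n,\qquad|m_n|^2\le\mu_n\cD_n,\label{p1}\\
|\theta^{-2}\one_{\{f<t\}}-\mu_n|\le C_tr^{-1}\cD_n,\qquad|\chi_n-\mu_n|\les\theta\lambda_n^{-1}\cD_n^{1/2}.\label{p2}
\end{gather}
If $\{f<3/4\}$ covers at most half of a horizontal square $Q\times\{z\}$, then
\begin{equation}\label{p3}
\Big(\int_Q\mu_n(\cdot,z)\Big)^{1/2}\les\int_Q\cD_n(\cdot,z).
\end{equation}
\end{lemma}
\begin{proof}
Let $\one:=\one_{\{f<1/2\}}$. We have $\cD\ges1$ where $f$ lies in a fixed compact subset of $(0,1)$, and $\cD\ges f^2$ where $f<1/2$. The second expression for $\widetilde B$ therefore gives
\[
|\widetilde B'-\one B'|\les\cD,\qquad|\widetilde B_3-\one|\les\cD+\one|B_3-1+f^2|\le\cD+\one\,\cD^{1/2}.
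\]
Similarly $|\one_{\{f<t\}}-\one|\le C_t\cD$ and $|1-f^2-\one|\les\cD^{1/2}$. Rescaling yields \eqref{p1} and \eqref{p2}.

For \eqref{p3}, let $k$ be Lipschitz with $k=1$ on $[0,\frac12]$ and $k=0$ on $[\frac34,\infty)$. Then $|\nabla'_yk(f)|\les\cD$, that is, $|\nabla'_xk(f)|\les\theta\cD_n$. Since $k(f)$ vanishes on half of $Q$, the Sobolev-Poincar\'e inequality gives $\|k(f)\|_{L^2(Q)}\les\theta\int_Q\cD_n$. The left-hand side is at least $\theta(\int_Q\mu_n)^{1/2}$.
\end{proof}

In particular, by \eqref{total} and \eqref{p1} there is a height $z_n$ with
\begin{equation}\label{good}
\int_{Q_{L_n}}\cD_n(\cdot,z_n)\les\wE,\qquad\Big|\int_{Q_{L_n}}\mu_n(\cdot,z_n)-\Phi_n\Big|\les r^{-1/2}(\Phi_n+\wE).
\end{equation}

For $\Psi\in C_c^\infty(\R^2\times[0,\infty))$ and $\psi=\Psi(\cdot,0)$, the rescaled flux through the faces is
\begin{equation}\label{faces}
\Gamma_n^\pm(\psi):=\theta^{-2}\int B_3(\ell x',\pm\alpha)\psi(x')\,dx'=\bar\mu_n\int\psi-\int H_n^\pm\cdot\nabla\Psi .
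\end{equation}
We compare it with $M_{n,\psi}(z):=\int\psi\,\tilde\mu_n(\cdot,z)$. This function is absolutely continuous, with derivative $\int\nabla\psi\cdot\tilde m_n(\cdot,z)$.

\begin{lemma}\label{mass}
Let $\psi\in C_c^\infty(\R^2)$ and $D:=\int_{\supp\psi\times(-1,1)}\cD_n$. Then
\begin{equation}\label{trace}
\Big|\Gamma_n^+(\psi)-\alpha\int_{1-1/\alpha}^1M_{n,\psi}\,dz\Big|\le o(1)D^{1/2},
\end{equation}
and similarly on the lower face. Moreover, for large $n$,
\begin{equation}\label{massbound}
\sup_zM_{n,\psi^2}(z)+\int\psi^2\mu_n\,dx\les|\Gamma_n^+(\psi^2)|+\|\nabla\psi\|_\infty^2D+o(1)(1+D).
\end{equation}
The terms $o(1)$ depend only on $\psi$ and on the parameters, and the implicit constant does not depend on $\psi$.
\end{lemma}
\begin{proof}
Let $\hat\psi(y'):=\psi(y'/\ell)$, and let $Y$ be the layer $\{\alpha-1<y_3<\alpha\}$. Testing $\Div B=0$ with $(y_3-\alpha+1)\hat\psi$ gives
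\[
\Big|r^2\Gamma_n^+(\psi)-\int_YB_3\hat\psi\Big|\le\int_Y|B'||\nabla\hat\psi| .
\]
Integrating by parts horizontally, $|\int_Y(\widetilde B_3-B_3)\hat\psi|\les\int_Y|p'||\nabla\hat\psi|$. Both right-hand sides are at most $\|\nabla\psi\|_{L^2}(r\alpha D)^{1/2}$. Dividing by $r^2$ proves \eqref{trace}, because $\alpha r^{-3}=\lambda_n^{-1/2}r^{-5/4}\to0$.

Let $V:=\int\psi^2\mu_n\,dx$, which is finite. By \eqref{p1}, the total variation of $M_{n,\psi^2}$ is at most $2\|\nabla\psi\|_\infty(VD)^{1/2}+o(1)D$. Hence, by \eqref{trace},
\[
\sup M_{n,\psi^2}\le|\Gamma_n^+(\psi^2)|+2\|\nabla\psi\|_\infty(VD)^{1/2}+o(1)(1+D).
\]
By \eqref{p1} again, $V\le2\sup M_{n,\psi^2}+o(1)(V+D)$. Young's inequality now gives \eqref{massbound}.
\end{proof}

\begin{proposition}\label{local}
Let $O\subset\R^2$ be open. Assume that for every compact $Y\subset O$,
\[\sup_n\Big(\int_{Y\times(-1,1)}\cD_n+\lambda_n\int_{Y\times(0,\infty)}|H_n|^2\Big)<\infty .\]
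Then there are a weakly continuous family $(\mu_z)_{z\in[-1,1]}$ of positive Radon measures on $O$, a measure $m=v\mu$ and fields $H^\pm$ such that, along a subsequence, the following hold.
\begin{enumerate}
\item[(i)] $\mu_n\wto\mu$, $\chi_n\wto\mu$, $m_n\wto m$, and $\partial_z\mu+\Div'm=0$.
\item[(ii)] If $z_n\to z$ and $\cD_n(\cdot,z_n)$ is bounded in $L^1_\loc(O')$ for an open set $O'\subset O$, then $\mu_n(\cdot,z_n)\wto\mu_z$ in $O'$.
\item[(iii)] $H_n^\pm\wto H^\pm$ locally in $L^2$, with $H^\pm=0$ if $\lambda=\infty$. For $\Psi\in C_c^\infty(O\times[0,\infty))$,
\[\int\Psi(\cdot,0)\,d(\mu_{\pm1}-\bar\mu)=-\int H^\pm\cdot\nabla\Psi .\]
\item[(iv)] For every open $O'\subset O$, $\ \liminf_n\int_{O'\times(-1,1)}\cW_n\ge(1-\delta)I(\mu,m;O')$.
\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{faces} and \eqref{massbound}, $\mu_n$ is locally bounded in $L^1$. By \eqref{p1} so is $m_n$. Lemma \ref{pointwise} shows that $\tilde\mu_n-\mu_n$, $\chi_n-\mu_n$ and $\tilde m_n-m_n$ tend to $0$ locally in $L^1$. We extract weak limits, and these satisfy the continuity equation. Since $|m_n|^2/\mu_n=r\theta^{-2}\one_{\{f<1/2\}}|B'|^2$, the lower semicontinuity theorem \cite[Theorem 2.34]{AFP} gives $m=v\mu$ and the kinetic part of (iv).

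By \eqref{massbound} and \eqref{p1}, $\int_{Y\times(z,\tilde z)}\mu_n\le C_Y|z-\tilde z|+o(1)$. Hence, for $\psi\in C_c^\infty(O)$,
\[|M_{n,\psi}(z)-M_{n,\psi}(\tilde z)|\le C_\psi|z-\tilde z|^{1/2}+o(1)\]
uniformly in $z$ and $\tilde z$. So $M_{n,\psi}$ converges uniformly to a continuous function. It follows that $\mu=\mu_z\otimes dz$ with $\mu_z$ weakly continuous, and that the limit is $\int\psi\,d\mu_z$. Together with \eqref{p1} this proves (i) and (ii), and together with \eqref{faces} and \eqref{trace} it proves (iii).

It remains to treat the perimeter term. We may assume $O'\Subset O$. By the coarea formula, the first part of $\int_{O'}\cW_n(\cdot,z)$ is
\[
P_n(z):=\int_0^1\omega(t)\,\theta^{-1}\Per(\{f<t\}\cap\{x_3=z\};O')\,dt .
\]
Fix $\eps>0$ and a height $z$ at which $\liminf_n\big(P_n(z)+\eps\int_{O'}\cD_n(\cdot,z)\big)$ is finite, and take a subsequence realizing this limit. By (ii) and \eqref{p2}, the sections of $\theta^{-2}\one_{\{f<t\}}$ converge to $\mu_z$ in $O'$ for every $t\in(0,1)$. By Lemma \ref{iso} and Fatou's lemma in $t$, the limit is at least
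\[2\sqrt\pi\Big(\int_0^1\omega\Big)P(\mu_z;O')\ge(1-\delta)KP(\mu_z;O').\]
We apply Fatou's lemma in $z$ and let $\eps\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}(i)}\label{sec:prooflower}

\step{1 (Quantization)} Consider the section $y_3=\alpha z_n$, with $z_n$ as in \eqref{good}. In the variable $y'$ we have $\int_{Q_\Lambda}\cD\les r$ and $|Q_\Lambda\cap\{f<1/2\}|\les r^2$ on this section.

Take a line parallel to a coordinate axis on which $\min f<1/4$. Either $f<1/2$ on the whole line, or $f$ crosses $[\frac14,\frac12]$. In the latter case the integral of $\cD$ over one period of the line is bounded from below. Such lines therefore form a set of measure at most $C(r^2/\Lambda+r)$, which is $o(\Lambda)$ because $\Lambda\ges\ell\gg r$.

So for large $n$ there is a translate $Q$ of $Q_\Lambda$ such that $u$ is of class $H^1$ on $\partial Q$, $f\ge1/4$ there, and Stokes' formula holds for $A$ on $Q$. The circulation of the periodic field $j/f^2$ along $\partial Q$ vanishes. Hence
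\[
2\pi\deg(u/f,\partial Q)=\oint_{\partial Q}\Big(\frac j{f^2}+qA\Big)\cdot dl=q\int_QB_3=q\beta\Lambda^2 .
\]

\step{2 (Case (a))} Apply Proposition \ref{local} with $O=\R^2$. The limits are $L$-periodic, and $\mu$ has flux $\Phi$ because $\int_{Q_{L_n}}\tilde\mu_n\,dx'=\Phi_n$. Choose a translate $Q$ of $Q_L$ with $\mu(\partial Q\times[-1,1])=0$, and apply (iv) to smaller squares that exhaust $Q$. By (iii), $\int_{Q\times(0,\infty)}|H^\pm|^2\ge\|\mu_{\pm1}-1\|^2_{H^{-1/2}(\T_L)}$, and $\mu_{\pm1}=1$ if $\lambda=\infty$. Thus \eqref{total} gives $\liminf\wE\ge(1-\delta)J(\mu)$. The limit $\mu$ does not depend on $\delta$, and we let $\delta\to0$.

\step{3 (Case (b))} We may assume $z_n\to z_*$. Tile $\T_{L_n}$ by squares $Q_n^k$ with side in $[1,2]$, ordered so that $\phi_n^k:=\int_{Q_n^k}\mu_n(\cdot,z_n)$ is nonincreasing in $k$. By \eqref{good} and \eqref{p2}, the set $\{f<3/4\}$ has area $O(\theta^2)$ in this section, so \eqref{p3} applies to every square. We get $\sum_k\phi_n^k\to\Phi$ and $\sum_k(\phi_n^k)^{1/2}\les1$. Hence
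\[\sum_{k>N}\phi_n^k\les(\phi_n^N)^{1/2}\les N^{-1/2}.\]
Along a subsequence, $\phi_n^k\to\phi^k$ for each $k$, and $\sum_k\phi^k=\Phi$.

We may also assume that each distance $\dist(Q_n^k,Q_n^l)$ either stays bounded or diverges. Boundedness is an equivalence relation on $\{k:\phi^k>0\}$. For each class $j$, let $x_n^j$ be the center of one of its squares. Proposition \ref{local}, applied after translation by $x_n^j$, gives measures $\mu^j$ on $\R^2\times[-1,1]$.

Their total mass is at most $\lim\int_{Q_{L_n}\times(-1,1)}\mu_n=2\Phi$. The corresponding $m^j$ are finite as well, so $\mu_z^j(\R^2)$ does not depend on $z$. By (ii), $\mu^j_{z_*}(\R^2)$ is at least the sum of the $\phi^k$ in class $j$. So the total flux is exactly $\Phi$.

Finally, balls of fixed radius around finitely many of the $x_n^j$ are disjoint for large $n$. Thus \eqref{total}, (iii) and (iv) give $\liminf\wE\ge(1-\delta)\sum_jJ(\mu^j)$. \qed

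\section{Upper bound}\label{sec:upper}

\begin{proposition}\label{upper}
Assume \eqref{quant} and $\Phi_n\to\Phi$. Let $\mu$ be a regular measure in case (a), or a finite family of regular measures in case (b), of flux $\Phi$. For every $\eps>0$ there are admissible pairs converging to $\mu$ with $\limsup_n\wE\le J(\mu)+\eps$.
\end{proposition}

In this section constants may depend on $\mu$. We first place $\mu$ on $\T_{L_n}$ with flux $\Phi_n$. To this end we multiply all fluxes by $\Phi_n/\Phi$. In case (a) we also dilate horizontally by $L_n/L$, and in case (b) we translate $\mu^j$ to $x_n^j:=(jL_n^{1/2},0)$. We keep the name $\mu$ for the result. By \eqref{kernel}, the quantity
\[I(\mu)+\lambda_n\sum_\pm\|\mu_{\pm1}-\bar\mu_n\|^2_{H^{-1/2}(\T_{L_n})}\]
converges to the original value $J(\mu)$. If $\lambda=\infty$, its second term is zero.

Next we truncate and quantize the graph. Choose $k_n$ with $2^{k_n}\le r^{1/2}<2^{k_n+1}$. Keep the first $k_n$ generations of each tree, and continue every leaf to the face by a vertical edge. The flux quantum is $\qq:=2\pi/(qr^2)\les r^{-2}$, and $\Phi_n\in\qq\N$ by \eqref{quant}. Round the weights $\pi_i$ to multiples of $\qq$ with the same sum and with errors $O(\qq)$. At each splitting in the trees, share the quanta as evenly as possible.

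Flux is still conserved at the vertices. The error on every edge is $O(\qq)$, since it is divided by four at each splitting before a new error of at most $\qq$ is added. The relative errors are thus $O(1/r)$. From now on $\phi_e$ denotes the rounded flux.

Count the edges of the finite part as generation $0$. There are at most $C4^k$ edges of generation $k$, and they satisfy $\phi_e\sim4^{-k}$, $t_e\sim3^{-k}$ and $|\dot X_e|\les(3/2)^k$. Consequently the sum in \eqref{Igraph} for the new graph is $I(\mu)+o(1)$, and
\begin{equation}\label{edges}
\sum_e\Big(t_e\sqrt{\phi_e}+\frac{\phi_e^2}{t_e}\Big)\les1,\qquad\max_e\Big(|\dot X_e|+\frac{\sqrt{\phi_e}}{t_e}\Big)=o(r^{1/2}),\qquad\min_e\min\big(r\sqrt{\phi_e},\alpha t_e\big)\ges r^{1/2}.
\end{equation}

\subsection{Construction in the bulk}

We work in the variable $y$ and write $z=y_3/\alpha$. Fix $\delta\in(0,\frac1{10})$, and set $J_e:=(z_e^-+2\delta t_e,z_e^+-2\delta t_e)$ and $\varrho_e:=r(\phi_e/\pi)^{1/2}$.

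\begin{lemma}\label{tubes}
For large $n$ there are a closed periodic set $\Omega=\bigcup_e\Omega_e$ in the plate and a periodic divergence-free field $B^0=\one_\Omega\,(r^{-1/2}V,1)$ with the following properties.
\begin{enumerate}
\item[(i)] The components of each section $\Omega(z)$ are closed Jordan domains with areas in $(2\pi/q)\N$. The map $y_3\mapsto\Omega(z)$ is Lipschitz for the Hausdorff distance, with constant $o(1)$.
\item[(ii)] For $z\in[z_e^-,z_e^+]$, the set $\Omega_e(z)$ has area $r^2\phi_e$ and lies within distance $C\varrho_e$ of $\ell X_e(z)$. Its unit neighborhood exceeds it in area by at most $C\varrho_e$. In $\Omega_e$ one has $|V-\dot X_e|\le C\theta\sqrt{\phi_e}/(\delta t_e)$.
\item[(iii)] For $z\in J_e$, the set $\Omega_e(z)$ is the disk of radius $\varrho_e$ centered at $\ell X_e(z)$, and $V=\dot X_e$ there. Its distance from the other tubes is at least $\varrho_e$. The sections at $z=\pm1$ also consist of disks centered on the edges.
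\end{enumerate}
The constant $C$ does not depend on $\delta$.
\end{lemma}
\begin{proof}
\step{1 (Vertices)} At a vertex with position $Y$ and total flux $\phi$, take the disk of area $r^2\phi$ centered at $\ell Y$. The edges leaving upwards have distinct velocities. So we can choose a unit vector $\xi$ for which the numbers $\dot X_e\cdot\xi$ are distinct. In the trees one $\xi$ serves for all vertices.

Cut the disk by lines orthogonal to $\xi$ into pieces of areas $r^2\phi_e$, arranged in the order of $\dot X_e\cdot\xi$. For $z\in[z_e^-,z_e^-+\delta t_e]$, translate the piece of $e$ along with $\ell X_e(z)$ and let $V=\dot X_e$. By the ordering, the pieces separate at once. Treat the edges leaving downwards in the same way, with the direction of $z$ reversed. Then $B_3^0$ has no jump across the height of the vertex.

\step{2 (From a piece to a disk)} Scaled by $r\sqrt{\phi_e}$ about $\ell X_e(z)$, the piece of $e$ is a convex set of area $1$ contained in a disk of radius $C$ about the origin. It therefore contains a disk of radius $1/C$ about some point $\xi_0$. Its radial function $\mathsf R_0(\vartheta)$ about $\xi_0$ is Lipschitz, and bounded from above and below. For $t\in[0,1]$, in polar coordinates $(\varrho,\vartheta)$, set
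\[
\mathsf R_t^2:=(1-t)\mathsf R_0^2+\frac t\pi,\qquad N:=\frac{\varrho^2}{\mathsf R_t^2},\qquad\Sigma:=\frac12\int_0^\vartheta\mathsf R_t^2 .
\]
The set $\{N\le1\}$ has area $1$ for each $t$, and it is a disk for $t=1$. Since $\Sigma$ increases by $1$ over a full turn for every $t$, its gradient in the three variables is single valued. The field
\[\nabla\times\big(\min(N,1)\nabla\Sigma\big)=\one_{\{N<1\}}\nabla N\times\nabla\Sigma\]
is divergence free and bounded, and its $t$-component is $\one_{\{N<1\}}$.

We run this deformation on $[z_e^-+\delta t_e,z_e^-+2\delta t_e]$, with the pole placed at $(1-t)\xi_0$. We do the same at the other end of the edge, and translate the disk along the edge on $J_e$. Scaling back gives (ii), and \eqref{edges} gives the Lipschitz bound in (i).

\step{3 (Disjointness)} Let $e\ne e'$ be present at height $z$, and let $k$ be their generation. Suppose first that $z$ is within $\delta\min(t_e,t_{e'})$ of a common vertex. Then both tubes are as in Step 1, and they meet only at the height of the vertex. Otherwise $|X_e(z)-X_{e'}(z)|\ge c_\delta2^{-k}$. This holds by compactness in the finite part of the graph, and by self-similarity in the trees. The tubes have radius at most $C\theta\ell2^{-k}$ and $\theta\to0$, so the remaining claims follow.
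\end{proof}

\subsection{Boundary layer}

Let $\nu_n^\pm(x'):=\theta^{-2}\one_{\Omega(\pm1)}(\ell x')$, which has mean $\bar\mu_n$. Outside the plate we extend $B^0$ by the divergence-free field of least energy with these normal traces. Its contribution to $\wE$ is $\lambda_n\sum_\pm\|\nu_n^\pm-\bar\mu_n\|^2_{H^{-1/2}}$.

\begin{lemma}\label{boundary}
One has $\lambda_n\|\nu_n^\pm-\mu_{\pm1}\|^2_{H^{-1/2}(\T_{L_n})}\to0$.
\end{lemma}
\begin{proof}
The squares of the last generation have side $\eta_n\sim r^{-1/2}$, and there are at most $C\eta_n^{-2}$ of them. Let $\bar\nu_n^\pm$ be the average of $\nu_n^\pm$ over these squares. In each of them, $\nu_n^\pm$ equals $\theta^{-2}$ on a disk of area of order $\theta^2\eta_n^2$ and vanishes elsewhere. So $\|\nu_n^\pm-\bar\nu_n^\pm\|_{L^{4/3}}^2\les\eta_n^3/\theta$ in each square, and Lemma \ref{neutral} gives
\[
\lambda_n\|\nu_n^\pm-\bar\nu_n^\pm\|^2_{H^{-1/2}}\les\lambda_n\eta_n/\theta\sim\theta\to0 .
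\]
The function $\bar\nu_n^\pm-\mu_{\pm1}$ has mean zero, is $O(1/r)$, and is supported in a set of bounded area. By Lemma \ref{neutral} with a single square, it contributes at most $C\lambda_nr^{-2}\to0$.
\end{proof}

\subsection{Back to the full functional}

Fix a profile $(F,a)$ with $G(F,a)\le\sigma(\kappa)+\eps'$ and with $R\ge2$. Let $f^0(y):=\min\{1,\dist(y',\Omega(z))\}$. We insert the profile along the round parts of the tubes.

For $z\in J_e$, let $(\varrho,\vartheta)$ be polar coordinates about $\ell X_e(z)$, and let
\[s:=\frac{\varrho^2-\varrho_e^2}{2\varrho_e},\qquad a^0(s):=\min(s,0),\qquad N_e:=\{z\in J_e,\ |s|<R+1\}.\]
Gradients of $s$ and $\vartheta$ are taken in all three variables, so that
\begin{equation}\label{frame}
\varrho_e\nabla s\times\nabla\vartheta=(r^{-1/2}\dot X_e,1),\qquad dy=\varrho_e\,ds\,d\vartheta\,dy_3 .
\end{equation}
Let $\zeta_e(z)$ be piecewise affine, equal to $0$ outside $J_e$ and to $1$ at distance at least $\delta t_e$ from the complement of $J_e$. In $N_e$ we set
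\[
f:=(1-\zeta_e)f^0+\zeta_eF(s),\qquad\ba^0:=\varrho_ea^0(s)\nabla\vartheta,\qquad\ba:=\varrho_e\big((1-\zeta_e)a^0(s)+\zeta_ea(s)\big)\nabla\vartheta .
\]
Elsewhere we set $f:=f^0$ and $\ba=\ba^0:=0$. Then $f$ and $\ba-\ba^0$ are Lipschitz and periodic.

Let $A^0\in H^1_\loc(\R^3;\R^3)$ satisfy $\nabla\times A^0=B^0$ and $\Div A^0=0$, as in \cite[Lemma 4.8]{COS}. It is continuous in the open plate, where $B^0$ is bounded. Let $U$ be the union of the sets $N_e$ and of the complement of $\Omega$ in the open plate. It is open, its sections are connected, and $f=0$ outside $U$.

By \eqref{frame}, the field $Z:=q(A^0-\ba^0)$ is continuous and curl free in $U$. Every horizontal loop in $U$ can be deformed within its section so as to avoid $\Omega$. So the circulation of $Z$ along it lies in $2\pi\Z$, by Stokes' theorem and Lemma \ref{tubes}(i).

As in \cite[Proposition 7.8]{CGOS}, it follows that there is $w:U\to S^1$ with $\nabla w=iZw$. Indeed, near any height we can choose a vertical segment in $U$ and integrate $Z$ first along it and then horizontally. This is well defined modulo $2\pi$, and it has gradient $Z$ because $Z$ is curl free. Two such functions on overlapping intervals of heights differ by a constant, so they can be patched together.

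We finally set $u:=fw$ in $U$, $u:=0$ elsewhere, and $A:=A^0+\ba-\ba^0$. Then
\[\nabla_{qA}u=(\nabla f-iqf\ba)\,w,\qquad j=-qf^2\ba\qquad\text{in }U,\]
and the pair $(u,A)$ is admissible. Its field is $B=\nabla\times\ba$ in the sets $N_e$, and $B=B^0$ elsewhere.

\subsection{Proof of the upper bound}\label{sec:proofupper}

\begin{proof}[Proof of Proposition \ref{upper}]
We estimate $\cE$ in three regions. In $\Omega\setminus\bigcup_eN_e$ we have $f=0$ and $B_3=1$, so $\cE=r^{-1}|V|^2$.

Outside $\Omega\cup\bigcup_eN_e$ we have $\cE=|\nabla f^0|^2+(1-(f^0)^2)^2\les1$. This vanishes except in the unit neighborhoods of the sets $\Omega_e(z)$ with $z\notin J_e$. Its integral is therefore at most $C\delta\sum_e\alpha t_e\varrho_e$.

In $N_e$, \eqref{edges} gives $|\nabla s|=1+o(1)$, $\varrho_e|\nabla\vartheta|=1+o(1)$, $r^{-1/2}\dot X_e=o(1)$ and $\partial_{y_3}\zeta_e=o(1)$, uniformly in $e$. If $\kappa>0$, then $q_n$ converges. If $\kappa=0$, then $f\ba=0$ by the choice of the profile. In both cases $\cE$ is bounded in $N_e$. Where $\zeta_e=1$, it equals the integrand of $G(F,a)$ up to $o(1)$. By \eqref{frame},
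\[\int_{N_e}\cE\le2\pi\varrho_e\,\alpha t_e\big(G(F,a)+C\delta+o(1)\big),\]
where $C$ depends on the profile. Since $2\pi\varrho_e=2\sqrt\pi\,r\sqrt{\phi_e}$, adding the three contributions gives
\[
\frac1{r\alpha}\int\cE\le\sum_et_e\sqrt{\phi_e}\big(K+2\sqrt\pi\eps'+C\delta+o(1)\big)+\sum_et_e\phi_e\Big(|\dot X_e|+\frac{C\theta\sqrt{\phi_e}}{\delta t_e}\Big)^2 .
\]
By \eqref{edges} and the triangle inequality in $\ell^2$, the correction to $|\dot X_e|$ changes the last sum by $o(1)$. Lemma \ref{boundary} takes care of the exterior term. Choosing first $\eps'$ and then $\delta$ small, we obtain $\limsup\wE\le J(\mu)+\eps$.

After rescaling, $\theta^{-2}\one_\Omega$ converges to $\mu$ by Lemma \ref{tubes}(ii), and it differs from $\mu_n$ by $O(1/r)$ in $L^1$. By \eqref{p2}, $\chi_n$ has the same limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
In case (a), we combine Propositions \ref{density} and \ref{upper} and take a diagonal sequence. This is possible because the $\mu_n$ are positive measures with locally bounded mass, and $\chi_n-\mu_n\to0$ locally in $L^2$. In case (b), we first keep finitely many members of the family and multiply them by a factor close to $1$ to restore the flux. We then argue in the same way, letting the number of members grow slowly with $n$.
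\end{proof}

\section{Large periods}\label{sec:large}

\begin{proposition}\label{thermolower}
For all periods $\Lambda_n$ and all admissible pairs, $\liminf_n\wE(u_n,A_n)/\Phi_n\ge\Theta$.
\end{proposition}
\begin{proof}
We may assume that $\wE/\Phi_n\to\Theta'<\infty$. Fix a small $\delta>0$. Constants $C$ may depend on $\Theta'$, $\kappa$ and $\lambda$, and constants $C_\delta$ also on $\delta$. If $\lambda=\infty$, all terms containing the limit fields $H^\pm$ are to be omitted.

\step{1 (Choice of a cell)} Fix $\zeta_1\in C_c^\infty(Q_1\times[0,1);[0,1])$ with $\int\zeta_1(\cdot,0)^2\ge1-\delta$. Let $\eps<\delta$ and $S_0$ be such that $1/\eps$ and $S_0$ are integers, which are large depending on $\delta$. The layers $\{\eps S<x_3<S\}$ with $S=S_0\eps^{-k}$ and $1\le k\le\eps^{-2}$ are disjoint. So, along a subsequence, one fixed $S\ge S_0$ satisfies
\[\lambda_n\int_{Q_{L_n}\times(\eps S,S)}|H_n|^2\le\eps^2\wE .\]
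Let $\zeta:=\zeta_1(\cdot/S)$ and $\psi:=\zeta(\cdot,0)$, and take $z_n$ as in \eqref{good}. For $\xi\in\R^2$ and $Q:=\xi+Q_S$, define
\begin{align*}
\cF_n(\xi)&:=\int_{Q\times(-1,1)}(\cW_n+\delta\cD_n)+\delta\int_Q\cD_n(\cdot,z_n)+\lambda_n\int_{Q\times(0,\infty)}|H_n|^2+\frac{\lambda_n}\eps\int_{Q\times(\eps S,S)}|H_n|^2,\\
\cM_n(\xi)&:=\int\psi^2(x'-\xi)\,\mu_n(x',z_n)\,dx' .
\end{align*}
By \eqref{total} and \eqref{good}, the integral of $\cF_n$ over $\T_{L_n}$ is at most $(1+C\delta)S^2\wE$, and that of $\cM_n$ is at least $(1-\delta-o(1))S^2\Phi_n$. Hence there is a point, which we translate to the origin, where
\begin{equation}\label{ratio}
\cF_n<(\Theta'+C\delta)\cM_n .
\end{equation}

\step{2 (The cell carries a flux of order one)} By \eqref{faces} and \eqref{ratio}, $|\Gamma_n^+(\psi^2)|\le S^2+C_\delta(S\cM_n)^{1/2}$. Then \eqref{massbound} and \eqref{p1} give
\[
\cM_n\le CS^2+C_\delta(S\cM_n)^{1/2}+C_\delta S^{-2}\cM_n+o(1)(1+\cM_n).
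\]
If $S_0$ is large, this shows that $\cM_n$, and hence $\cF_n$, is bounded. Using \eqref{p2}, we see that $\{f<3/4\}$ has area at most $\delta S^2+o(1)$ in $Q_S\times\{z_n\}$. So \eqref{p3} and \eqref{ratio} give $\cM_n^{1/2}\le C\cM_n/\delta$. Since $\cM_n>0$, it is bounded away from zero.

We apply Proposition \ref{local} in $Q_S$, with $z_n\to z_*$. Then $\cM_n\to\cM:=\int\psi^2d\mu_{z_*}>0$, and
\begin{equation}\label{cell}
I(\mu,m;Q_S)+\lambda\sum_\pm\int_{Q_S\times(0,\infty)}|H^\pm|^2+\frac\lambda\eps\sum_\pm\int_{Q_S\times(\eps S,S)}|H^\pm|^2\le(\Theta'+C\delta)\cM .
\end{equation}
Let $I^+$ be the part of $I(\mu,m;Q_S)$ coming from $z>0$, and write $H:=H^+$. After a reflection we may assume that
\begin{equation}\label{half}
2I^++2\lambda\int_{Q_S\times(0,\infty)}|H|^2\le(\Theta'+C\delta)\cM .
\end{equation}

Let $\cM^*:=\sup_z\int\psi^2d\mu_z$. By the Cauchy-Schwarz inequality and \eqref{cell}, $\int|\nabla\psi^2|\,d|m|\le C_\delta S^{-1}(\cM^*\cM)^{1/2}$. By the continuity equation, the left-hand side bounds the oscillation of $z\mapsto\int\psi^2d\mu_z$. For large $S_0$ we deduce that
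\begin{equation}\label{leak}
\int|\nabla\psi^2|\,d|m|\le\delta\cM,\qquad\Big|\int\psi^2d\mu_1-\cM\Big|\le\delta\cM .
\end{equation}

\step{3 (A subsystem inside the cell)} We use Smirnov's decomposition \cite[Theorem C]{Smirnov}. Let $\mathsf T$ be a finite vector measure whose divergence is a finite measure. Assume that $\varphi\mathsf T$, with $0\le\varphi\le1$, is divergence free only if it is zero. Then $\mathsf T$ is a superposition, without cancellation, of oriented rectifiable arcs. Their initial and final points are distributed according to the positive and negative parts of $\Div\mathsf T$.

We apply this to $\mathsf T:=\psi^2(v,1)\mu$, restricted to $0<z<1$. The hypothesis is checked by testing with the function $z$. We have
\[\Div\mathsf T=\nabla\psi^2\cdot m+\psi^2\mu_0\otimes\delta_0-\psi^2\mu_1\otimes\delta_1 .\]
The arcs are tangent to $(v,1)$, so they are graphs of paths with $\dot\gamma=v$. We keep those that run from $z=0$ to $z=1$. They define a measure $\hat\Pi$ on paths in $Q_S$ with $\hat\mu_z\le\psi^2\mu_z$, and hence with $I(\hat\Pi)\le I^+$. By \eqref{leak}, the measure $\psi^2\mu_1-\hat\mu_1$ has mass at most $\delta\cM$.

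\step{4 (The exterior field)} Let $g:=\psi^2(\mu_1-\bar\mu)$. By Proposition \ref{local}(iii), for every smooth $\Psi$,
\begin{equation}\label{cut}
\int\Psi(\cdot,0)\,dg=-\int\zeta^2H\cdot\nabla\Psi-\int\Psi\,H\cdot\nabla\zeta^2 .
\end{equation}
We have $\|\nabla\zeta^2\|_{L^3}\le C_\delta$ and $\|\nabla\zeta^2\|_{L^3(\{x_3<\eps S\})}\le C_\delta\eps^{1/3}$. Splitting at the height $\eps S$ and using \eqref{cell},
\[\|H\cdot\nabla\zeta^2\|_{L^{6/5}}\le C_\delta(\eps^{1/3}+\eps^{1/2})\cM^{1/2}\le\delta\cM^{1/2}\]
if $\eps$ is small. In case (a) we apply \eqref{cut} to $\Psi-\bar\Psi$ and use \eqref{sobolev}. In case (b) we use the Sobolev inequality in the half-space. We obtain
\begin{equation}\label{ext}
\lambda\|g-\bar g\|^2_{H^{-1/2}(X)}\le\lambda\int_{Q_S\times(0,\infty)}|H|^2+C\delta\cM .
\end{equation}
Here $X=\T_S$ and $\bar g$ is the mean of $g$ in case (a), while $X=\R^2$ and $\bar g=0$ in case (b). If $\lambda=\infty$, then simply $g=0$.

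\step{5 (Conclusion)} In case (b), extend $\hat\mu$ evenly to $z<0$. Its flux is at least $(1-2\delta)\cM$. Since $\hat\mu_1\le g$, \eqref{kernel}, \eqref{ext} and \eqref{half} give $J(\hat\mu)\le(\Theta'+C\delta)\cM$. Hence $\Theta\le\Theta'+C\delta$.

In case (a), \eqref{cut} with $\Psi=1$ gives $|g(Q_S)|\le C_\delta(S\cM)^{1/2}$. Together with \eqref{leak}, this shows that $\cM=(1+O(\delta))S^2$ and $\bar g=O(\delta)$ for large $S_0$. The measure $\nu:=1+g=\psi^2\mu_1+1-\psi^2$ satisfies $\nu\ge\hat\mu_1$, and $\nu-\hat\mu_1$ has mass at most $C\delta S^2$.

In each of the $S^2$ unit squares of $Q_S$, we add to $\hat\Pi$ the tree of Lemma \ref{tree} of height $1$ whose trace at $z=1$ is $\nu-\hat\mu_1$. By the Cauchy-Schwarz inequality this costs at most $C\delta^{1/2}S^2$ in total. We divide the result by $1+\bar g$ and extend it evenly to $z<0$. This is a measure on $\T_S\times[-1,1]$ of flux $S^2$, with traces $1+(g-\bar g)/(1+\bar g)$. By \eqref{half} and \eqref{ext}, its energy $J$ is at most $(\Theta'+C\delta^{1/2})S^2$. Hence $\Theta\le\Theta'+C\delta^{1/2}$.

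In both cases we conclude by letting $\delta\to0$.
\end{proof}

\begin{proposition}\label{thermoupper}
If \eqref{quant} holds and $\Phi_n\to\infty$, then $\limsup_n\Phi_n^{-1}\inf\wE\le\Theta$.
\end{proposition}
\begin{proof}
By Proposition \ref{density}, it suffices to prove the bound with $J(\mu)/\Phi$ in place of $\Theta$, for a regular measure $\mu$ of flux $\Phi$. Let $N:=\lfloor(\Phi_n/\Phi)^{1/2}\rfloor$, and divide $\T_{L_n}$ into $N^2$ equal cells. The flux per cell $\Phi_n/N^2$ tends to $\Phi$. We adapt $\mu$ to one cell as at the beginning of Section \ref{sec:upper}, and repeat it periodically. We again call the result $\mu$.

The flux per cell need not be a multiple of $\qq$. Write $\Phi_n/\qq=n_0N^2+n_1$ with integers $n_0$ and $0\le n_1<N^2$. Round the weights $\pi_i$ in each copy so that they sum to $n_0\qq$. Number the cells $c=1,\dots,N^2$ so that consecutive cells are adjacent. Add one quantum to the first path of copy $c$ whenever $\lfloor cn_1/N^2\rfloor>\lfloor(c-1)n_1/N^2\rfloor$.

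The total flux is now $\Phi_n$. The rounding errors of copy $c$ add up to $\qq(w_c-w_{c-1})$, where
\[w_c:=\lfloor cn_1/N^2\rfloor-cn_1/N^2,\qquad|w_c|\le1,\qquad w_0=w_{N^2}=0 .\]

All estimates of Section \ref{sec:upper} are local and add up over the cells, except the bound on $\bar\nu_n^\pm-\mu_{\pm1}$ in Lemma \ref{boundary}. To replace it, let $\varphi_c$ be the normalized indicator function of a grid square in cell $c$. Attributing the rounding error of each path to its copy, and summing by parts, we can write
\[
\bar\nu_n^\pm-\mu_{\pm1}=\sum_cg_c+\qq\sum_c(w_c-w_{c-1})\varphi_c=\sum_cg_c+\qq\sum_{c<N^2}w_c(\varphi_c-\varphi_{c+1}).
\]
Here each $g_c$ has mean zero and satisfies $\|g_c\|_{L^{4/3}}\les1/r$. It is supported within a bounded number of cells from cell $c$. By Lemma \ref{neutral},
\[\lambda_n\|\bar\nu_n^\pm-\mu_{\pm1}\|^2_{H^{-1/2}}\les N^2\lambda_nr^{-2}=o(N^2).\]
Hence, for every $\eps>0$, the construction yields $\wE\le N^2(J(\mu)+\eps+o(1))$, where $J(\mu)$ is the energy of the original measure. Dividing by $\Phi_n=N^2(\Phi+o(1))$ concludes the proof.
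\end{proof}

\end{document}
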